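\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\SD}{\mathsf{SD}}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\NC}{\mathsf{NC}^1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

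\title{Sampling Lower Bounds for Polynomials of Large Degree\\ and for Circuits with Parity Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\eps>0$ we construct an explicit code with $k$ message bits and length $k^{O(1)}$ that polynomials cannot sample. A random codeword has statistical distance at least $1-2^{5-k^{1-\eps}/d^2}$ from the output of every degree-$d$ polynomial map, over any field and on any number of random bits. It follows that an explicit distribution on $n$ bits has distance $1-2^{-n^{\Omega(1)}}$ from the output of every $\AC[q]$ circuit of size $2^{n^{\Omega(1)}}$, for each fixed depth and prime power $q$. This extends the Razborov--Smolensky lower bound from computing to sampling. The proof combines Smolensky's degree filtration with a Poincar\'e inequality for Bruhat--Tits buildings.
\end{abstract}

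\section{Introduction}

Razborov and Smolensky \cite{Raz87,Smo87,Smo93} showed that low-degree polynomials, and hence small constant-depth circuits with parity gates, cannot compute Majority. Chattopadhyay, Hatami, Lee, Lovett, Tal, and Viola \cite{CHLLTV} recently proved a strong average-case version: a suitable XOR of majorities on $k$ bits has correlation $2^{-\Omega(k/d^2)}$ with every Boolean-valued polynomial of degree $d$.

A more demanding goal is a lower bound for \emph{sampling} \cite{Vio12}. A sampler receives as many random bits as it likes and only has to produce the right output distribution. We measure its error by the statistical distance
\[
 \SD(X,Y)\coloneqq 1-\sum_x\min\{\Pr[X=x],\Pr[Y=x]\},
\]
and write $U_m$ for a uniform string in $\zo^m$. Correlation bounds do not imply sampling lower bounds. For example, $\AC$ circuits sample the pair $(x,\mathsf{Maj}(x))$ with exponentially small error \cite{Vio12}. With one parity gate they therefore sample the input-output pairs of the hard function of \cite{CHLLTV}.

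Lovett and Viola \cite{LV12} proved that $\AC$ cannot sample a good code, and Beck, Impagliazzo, and Lovett \cite{BIL12} raised the distance to $1-2^{-n^{\Omega(1)}}$. These proofs rest on the low noise sensitivity of $\AC$. A single layer of parity gates destroys that property, and in fact samples every binary linear code. To our knowledge, no explicit distribution on $n$ bits was known to be at even constant distance from all $\AC[2]$ samplers, or from all samplers of degree $\log^2 n$ over $\F_2$.

We construct such a distribution, with distance exponentially close to one. A \emph{degree-$d$ map} over a field $\F$ is a map $P\colon\zo^m\to\F^n$ whose coordinates are polynomials of total degree at most $d$. Throughout, $d\ge1$ and $\log$ is in base two.

\begin{maintheorem}\label{thm:main}
For every $\eps>0$ there is an explicit injective map $\Enc\colon\zo^k\to\zo^n$, with $n=k^{O(1)}$, such that the following holds for all large $k$. For every field $\F$, every $m$, and every degree-$d$ map $P\colon\zo^m\to\F^n$,
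\[
 \SD\bigl(P(U_m),\Enc(U_k)\bigr)\ \ge\ 1-2^{\,5-k^{1-\eps}/d^2}.
\]
\end{maintheorem}

The map $\Enc$ is computable in polynomial time and in $\NC$. The exponent in $n=k^{O(1)}$ and the threshold on $k$ depend only on $\eps$.

Up to the factor $k^\eps$, the exponent in Theorem~\ref{thm:main} is the one obtained in \cite{CHLLTV} for computing a function of $k$ bits. The theorem applies up to degree nearly $\sqrt k$. A sampling lower bound for $\Enc(U_k)$ at degree $k^{1/2+\Omega(1)}$ would force some bit of $\Enc$ to have probabilistic degree $k^{1/2+\Omega(1)}$. That would break the square-root barrier, which is the first open problem in \cite{CHLLTV}.

\paragraph{Applications.}
The main application is to circuits. A single explicit distribution on $n$ bits has distance $1-2^{-n^{\Omega(1)}}$ from the output of every $\AC[q]$ circuit of size $2^{n^{\Omega(1)}}$, for each fixed depth and prime power $q$. In particular, $\NC$ samples distributions that $\AC[q]$ cannot approximate. See Section~\ref{sec:circuits}.

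We also obtain lower bounds for succinct data structures. Suppose that $z\in\zo^k$ is stored in $k+r$ bits by an arbitrary encoding, and that each bit of $\Enc(z)$ is a degree-$d$ polynomial in the stored bits. Then $r\ge k^{1-\eps}/d^2-5$. The same argument handles queries answered by $\AC[q]$ circuits that read the whole memory. See Section~\ref{sec:ds}.

\paragraph{Paper organization.}
Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:proof} gives it in full. The applications are in Section~\ref{sec:apps} and open problems are in Section~\ref{sec:open}.

\section{Proof Overview}\label{sec:overview}

Suppose, for simplicity, that a degree-$d$ map $P$ sends $\zo^k$ bijectively onto the code. Then $P(y)=\Enc(Z(y))$ for a permutation $Z$ of $\zo^k$. We know nothing about $Z$, so we cannot name a function of the seed $y$ that is hard for polynomials. We need an obstruction that survives every relabeling of the cube.

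\paragraph{The degree filtration as a point in a metric space.}
Smolensky's argument uses the chain $W_0\subseteq W_1\subseteq\cdots$, where $W_j$ is the space of functions of degree at most $j$. The dimension of $W_j$ grows slowly: it takes about $\sqrt k$ steps to go from a small fraction of $2^k$ to a large one. We regard this chain as a single point $h$ in the metric space of all filtrations.

A function $F$ \emph{splits} a filtration if each of its subspaces is closed under restriction to the fibers of $F$. Let $\cost(F)$ be the distance from $h$ to the nearest filtration split by $F$. In suitable units, a Boolean function of degree $d$ has cost $O(d)$, because multiplying by it shifts the chain by at most $d$ steps. An injective function has cost $\Omega(\sqrt k)$. So it is enough to design $\Enc$ so that, for \emph{every} filtration and every $Z$,
\begin{equation}\label{eq:goal}
 \cost(Z)\le O(k^{\eps})\cdot\max_i\ \cost\bigl(\Enc(Z)_i\bigr).
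\end{equation}

\paragraph{What the code must do.}
Inequality \eqref{eq:goal} plays the part that minimum distance plays in \cite{LV12}. It cannot follow from distance, since over $\F_2$ it fails for every binary linear code. Over $\mathbb C$, one can prove such inequalities by replacing subspaces with orthogonal projections, as Lubotzky and Zelmanov did for dimension expanders \cite{LZ08}. Over a finite field this tool is not available.

We use the geometry of the space of filtrations. It lies inside a Bruhat--Tits building, and Gromov and Schoen \cite{GS92} showed that harmonic maps into buildings are Euclidean outside a set of codimension two. So a spectral gap that is proved by integration by parts on a manifold carries over to filtrations, in every dimension and over every finite field. Matsushima's formula \cite{Mat62} gives such a proof for cocompact lattices $\Gamma$ in $\mathrm{SL}_3(\R)$. We obtain the following. If filtrations $x_\gamma$ are indexed by a finite quotient of $\Gamma$, and neighbors in the Cayley graph are within distance $\lambda$, then typical pairs are within distance $O(\lambda)$.

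\paragraph{Rounding and carries.}
We choose $\Gamma$ to be a group of integer matrices, and view $Z$ as a sequence of vectors modulo $B^{11}$ for a large constant $B$. Let $A_\gamma$ be $\gamma Z$ with its last base-$B$ digits dropped. These strings have three properties. Each $A_\gamma$ is shorter than $Z$ by a constant factor. For a generator $g$, the string $A_{g\gamma}$ is determined by $A_\gamma$ and a very short string of carries. Finally, for a suitable distant element $\tau$, the strings $A_\gamma$ and $A_{\tau\gamma}$ together determine $Z$.

Let $x_\gamma$ be the filtration nearest to $h$ that is split by $A_\gamma$. If the carries have small cost, then neighboring $x_\gamma$ are close. By the spectral gap, some $x_\gamma$ is close to $x_{\tau\gamma}$, and so it is nearly split by $Z$. Thus $Z$ costs little more than the shorter strings $A_\gamma$. Encoding the rounded strings and the carries recursively gives \eqref{eq:goal}.

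\paragraph{Long seeds and small overlap.}
In general the seed may be very long, and only an exponentially small fraction of seeds may produce codewords. A random projection shortens the seed and makes $P$ injective on many good seeds. We then use a window of the degree filtration in which the rank on good seeds at most doubles. If the good seeds have density $2^{-t}$, there is such a window of width about $\sqrt{k/t}$, up to a logarithmic factor.

\section{Proof of Main Result}\label{sec:proof}

We prove a more general theorem, which also covers samplers of lower entropy. We begin with the code.

\subsection{The Hard Distribution}\label{sec:code}

Fix a central division algebra $\mathcal D$ of dimension nine over $\mathbb Q$ and an order $\mathcal O\cong\Z^9$ in it. Then $\mathcal D\otimes\R$ is the algebra of real $3\times3$ matrices, and the elements of $\mathcal O$ of determinant one form a cocompact lattice in $\mathrm{SL}_3(\R)$; see \cite[Chapter~6]{Mor15}. Fix a torsion-free subgroup $\Gamma$ of finite index in this lattice, and a finite symmetric generating set $S$ of $\Gamma$. Constants that depend only on these choices are called absolute.

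For $x\in\mathcal O$, let $L_x$ be the $9\times9$ integer matrix of left multiplication by $x$. It is nonsingular when $x\ne0$. We write $\|\cdot\|$ for the maximum norm on $\Z^9$ and for the associated operator norm.

Let $B=2^\beta$ be sufficiently large, and put $M=B^{11}$ and $\Sigma=(\Z/M)^9$. The group $\Gamma$ acts on $\Sigma$ through its finite image $\overline\Gamma$ in $\mathrm{GL}_9(\Z/M)$. For $\gamma\in\overline\Gamma$ and $u\in\Sigma$, divide with remainder:
\[
 \gamma u=B\cdot A_\gamma(u)+r_\gamma(u),\qquad A_\gamma(u)\in(\Z/B^{10})^9,\quad r_\gamma(u)\in\{0,\dots,B-1\}^9.
\]
We call $A_\gamma(u)$ a \emph{rounding} of $u$. For $g\in S$, define the \emph{carry}
\[
 D_{\gamma,g}(u)\coloneqq\lfloor L_g\,r_\gamma(u)/B\rfloor\in\Z^9 .
\]
An element of $\Sigma$ takes $99\beta$ bits and a rounding takes $90\beta$ bits. A carry has norm at most $\|L_g\|$, so it takes $c_0$ bits for an absolute constant $c_0\ge1$.

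\begin{lemma}[Roundings]\label{lem:round}
For all sufficiently large $B$ the following hold.
\begin{enumerate}
\item For all $\gamma\in\overline\Gamma$ and $g\in S$, the maps $(A_\gamma,D_{\gamma,g})$ and $(A_{g\gamma},D_{\gamma,g})$ have the same fibers.
\item There is $\tau\in\Gamma$ such that $(A_\gamma,A_{\tau\gamma})$ is injective on $\Sigma$ for every $\gamma\in\overline\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $A_{g\gamma}=L_gA_\gamma+D_{\gamma,g}$ modulo $B^{10}$, and $L_g$ is invertible over $\Z$. This proves the first item.

For the second, suppose that $\tau x=x'$, where $x,x'\in\mathcal O$ have norm less than $B$ and $x\ne0$. Then $L_\tau=L_{x'}L_x^{-1}$. The matrices $L_x$ and $L_{x'}$ have entries $O(B)$, and $|\det L_x|\ge1$. By Cramer's rule, $\|L_\tau\|\le C_1B^9$ for an absolute constant $C_1\ge1$.

Since $\Gamma$ is infinite, the norms $\|L_\tau\|$ are unbounded. Multiplying by a generator changes the norm by at most a constant factor. So we can choose $\tau$ with $C_1B^9<\|L_\tau\|\le O(B^9)$.

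Now let $u,u'$ agree under both $A_\gamma$ and $A_{\tau\gamma}$. Then $\gamma(u-u')$ and $\tau\gamma(u-u')$ have integer representatives $x$ and $x'$ of norm less than $B$. The vector $\tau x-x'$ is divisible by $M$ and has norm $O(B^{10})<M$, so it is zero. By the choice of $\tau$ we have $x=0$, and hence $u=u'$.
\end{proof}

We apply $A_\gamma$ and $D_{\gamma,g}$ to strings over $\Sigma$ symbol by symbol, and write the results in binary.

\begin{definition}[The Code]
Let $k_0=9900\beta$ and $z\in\zo^k$. If $k\le k_0$, set $\Enc(z)=z$. Otherwise, pad $z$ with zeros and view it as a string of $\lceil k/(99\beta)\rceil$ symbols of $\Sigma$. Then $\Enc(z)$ is the concatenation of
\[
 \Enc(A_\gamma(z))\quad(\gamma\in\overline\Gamma)
 \qquad\text{and}\qquad
 \Enc(D_{\gamma,g}(z))\quad(\gamma\in\overline\Gamma,\ g\in S).
\]
\end{definition}

For $k>k_0$, each $A_\gamma(z)$ has at most $0.92k$ bits and each $D_{\gamma,g}(z)$ has at most $\eta k$ bits, where $\eta\coloneqq c_0/\beta$. We take $B$ large enough that $\eta\le0.92$. For constant $B$, the recursion has depth $O(\log k)$ and constant branching, so the length is $n=k^{O(1)}$. Each bit of a rounding or a carry depends on constantly many bits of $z$, through a fixed finite table. Hence $\Enc$ is computable in polynomial time and in $\NC$. It is injective by Lemma~\ref{lem:round} and induction.

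\subsection{Statement of the Main Result and Its Corollaries}

\begin{theorem}\label{thm:general}
For every $\eps>0$ there is a constant $B$ such that the following holds for all large $k$. Let $\F$ be a field, let $P\colon\zo^m\to\F^n$ be a degree-$d$ map, and let $1\le\kappa\le k$. Suppose that $P$ maps a set $Y\subseteq\zo^m$ into $\Enc(\zo^k)$, and that every codeword has at most $2^{m-\kappa}$ preimages in $Y$. Then
\[
 \frac{|Y|}{2^m}\le 2^{\,5-\kappa/(d^2k^\eps)}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For this code and every degree-$d$ map $P$:
\begin{enumerate}
\item $\SD(P(U_m),\Enc(U_k))\ge1-2^{5-k^{1-\eps}/d^2}$. This is Theorem~\ref{thm:main}.
\item If $P$ outputs only codewords, then $P(U_m)$ has min-entropy at most $5d^2k^\eps$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first item, add dummy inputs so that $m\ge k$. For each codeword, put $2^{m-k}$ of its preimages into $Y$, or all of them if there are fewer. Then $|Y|/2^m=1-\SD(P(U_m),\Enc(U_k))$, and Theorem~\ref{thm:general} applies with $\kappa=k$. For the second item, we may assume that the min-entropy $\kappa$ is at least one. It is at most $k$, and we take $Y=\zo^m$.
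\end{proof}

\paragraph{Comparison with previous bounds.}
Chattopadhyay, Goodman, and Gurumukhani \cite{CGG24} constructed extractors for polynomial sources over $\F_2$ of small degree and nearly full min-entropy. Sampling lower bounds for polynomials of small degree were proved by Khodabandeh and Shinkar \cite{KS26}, by Byramji, Kane, Morris, and Ostuni \cite{BKMO26}, and by Zhong \cite{Zho26}. As far as we know, none of these results reaches the polylogarithmic degrees needed to simulate $\AC[2]$. Corollary~\ref{cor:main} reaches degree $n^{\Omega(1)}$. Our distribution is more elaborate than theirs, and we have not tried to optimize the exponent relating $n$ to $k$.

\paragraph{Organization.}
Section~\ref{sec:filt} introduces filtrations. Section~\ref{sec:count} states the key lemma and deduces Theorem~\ref{thm:general} from it. Section~\ref{sec:split} proves the key lemma from a Poincar\'e inequality, which is proved in Section~\ref{sec:poincare}.

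\subsection{The Space of Filtrations}\label{sec:filt}

Let $\K$ be a finite field with at least three elements, let $\Omega$ be a nonempty finite set, and let $V=\K^\Omega$.

\begin{definition}[Filtration]
A \emph{filtration} is a function $h\colon V\to\R\cup\{\infty\}$, infinite exactly at $0$, such that $\{h\ge a\}$ is a subspace for every $a\in\R$. A basis is \emph{adapted} to $h$ if each of these subspaces is spanned by basis vectors.
\end{definition}

Any two filtrations $h,h'$ have a common adapted basis $(e_i)$, and the quantity
\[
 \dist(h,h')\coloneqq\Bigl(\sum_i\bigl(h(e_i)-h'(e_i)\bigr)^2\Bigr)^{1/2}
\]
does not depend on its choice. We write $\mathcal X$ for the set of filtrations with this distance.

We recall the standard description of $\mathcal X$; see \cite{GI63,Par00}. The non-archimedean norms on $V\otimes\K((t))$ form the metric space $\R\times\mathcal B$, where $\mathcal B$ is the Bruhat--Tits building of $\mathrm{SL}_{|\Omega|}$ over the local field $\K((t))$. This is a complete CAT(0) space. A filtration with adapted basis $(e_i)$ gives the norm $\|\sum_i\lambda_ie_i\|=\max_i|\lambda_i|\exp(-h(e_i))$. This identifies $\mathcal X$ isometrically with a closed convex subset of $\R\times\mathcal B$.

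In particular, every nonempty closed convex set $\mathcal C\subseteq\mathcal X$ has a nearest-point projection $\pi$. It is $1$-Lipschitz, and
\begin{equation}\label{eq:pyth}
 \dist(x,y)^2\ge\dist(x,\pi x)^2+\dist(\pi x,y)^2\qquad(x\in\mathcal X,\ y\in\mathcal C);
\end{equation}
see \cite[Proposition~II.2.4]{BH99}.

\begin{definition}[Splitting and Cost]
For a function $F$ on $\Omega$, with any range, let $\Split(F)$ be the set of filtrations whose subspaces are closed under multiplication by the indicator of every fiber of $F$. Given a filtration $h$, put $\cost(F)\coloneqq\dist(h,\Split(F))$.
\end{definition}

The set $\Split(F)$ depends only on the fibers of $F$. For a pair of functions we have $\Split(F,G)=\Split(F)\cap\Split(G)$.

\begin{lemma}\label{lem:proj}
The set $\Split(F)$ is nonempty, closed, and convex. Its projection $\pi_F$ maps $\Split(G)$ into $\Split(F,G)$. Moreover, $\cost(F,G)\le\cost(F)+\cost(G)$.
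\end{lemma}

\begin{proof}
Let $T_F$ be the group of functions $\Omega\to\K^\times$ that are constant on the fibers of $F$. It acts on $V$ by multiplication, and so on $\mathcal X$ by isometries. Since $|\K|\ge3$, its linear span is the span of the fiber indicators. Hence $\Split(F)$ is the fixed set of $T_F$, which is closed and convex. It contains the filtration that is zero on $V\setminus\{0\}$.

The group $T_G$ commutes with $T_F$. So it preserves $\Split(F)$ and commutes with $\pi_F$, which proves the second claim. Finally,
\[
 \cost(F,G)\le\dist(h,\pi_Fh)+\dist(\pi_Fh,\pi_F\pi_Gh)\le\cost(F)+\cost(G).\qedhere
\]
\end{proof}

\subsection{Proof of the Main Theorem by Dimension Counting}\label{sec:count}

The following lemma is the only property of the code that we use.

\begin{lemma}[Splitting]\label{lem:key}
For every $\alpha>0$ there is a constant $B$ such that, for all $\K$ and $\Omega$, every filtration $h$, every $k\ge1$, and every $Z\colon\Omega\to\zo^k$,
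\[
 \cost(Z)\le k_0\,k^{\alpha}\cdot\max_i\ \cost\bigl(\Enc(Z)_i\bigr).
\]
\end{lemma}

We show that a sampler would give a filtration violating this lemma. The first step shortens the seed. It is a variant of the input reduction of \cite{CGG24} that preserves degree over every field.

\begin{lemma}[Seed Reduction]\label{lem:seed}
Let $P,Y,\kappa$ be as in Theorem~\ref{thm:general}, let $\delta=|Y|/2^m$, and let $1\le\ell\le\kappa/(2\log(4k))$ be an integer. There are a degree-$d$ map $P'$ on $\zo^\ell$ and a set $Y'\subseteq\zo^\ell$ of density at least $\delta/2$ that $P'$ maps injectively into the code.
\end{lemma}

\begin{proof}
For each $j\in[m]$, choose $b_j\in\zo$ and $\sigma(j)\in[2\ell]$ uniformly and independently. Define $\phi\colon\zo^\ell\to\zo^m$ by $\phi(u)_j=b_j\oplus u_{\sigma(j)}$, where $u_i=0$ for $i>\ell$. Each coordinate of $\phi$ is $0$, $1$, $u_i$, or $1-u_i$. So $P'=P\circ\phi$ is a degree-$d$ map.

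Let $u,u'$ have Hamming distance $e\ge1$. Then $\phi(u)$ is uniform, and $\phi(u')$ is obtained from it by flipping each bit independently with probability $\theta=e/(2\ell)\le1/2$. By the small-set expansion theorem \cite[Section~9.5]{OD14}, both points lie in a given set of density $\mu$ with probability at most $\mu^{1/(1-\theta)}\le\mu^{1+\theta}$. The fibers of $P$ in $Y$ have densities at most $2^{-\kappa}$, summing to $\delta$. So both points lie in a common fiber with probability at most $\delta2^{-\kappa\theta}$. The sum of these bounds over $u'\ne u$ is
\[
 \delta\Bigl(\bigl(1+2^{-\kappa/(2\ell)}\bigr)^\ell-1\Bigr)
 \le\delta\Bigl(\bigl(1+\tfrac1{4\ell}\bigr)^\ell-1\Bigr)\le\frac\delta2 .
\]
Let $Y'$ consist of those $u$ for which $\phi(u)\in Y$ and no such collision occurs. Its expected density is at least $\delta/2$.
\end{proof}

The second step finds the filtration.

\begin{lemma}[A Window of Slow Growth]\label{lem:window}
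Let $\ell$ be even, let $w\ge1$ be an integer, and let $Y'\subseteq\zo^\ell$ have density $\delta'\ge15\exp(-\ell/(20000w^2))$. There are a nonempty $\Omega\subseteq Y'$, a filtration $h$ of $\K^\Omega$, and a number $\nu>0$ such that:
\begin{enumerate}
\item if $f\colon\Omega\to\zo$ agrees with a polynomial of degree at most $d$, then $\cost(f)\le2d\sqrt\nu$;
\item if $Z$ is injective on $\Omega$, then $\cost(Z)\ge w\sqrt{\nu/8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $T\subseteq\zo^\ell$, let $\rk_j(T)$ be the dimension of the space of functions on $T$ given by polynomials over $\K$ of degree at most $j$. Put
\[
 \Phi(j)\coloneqq2^{-\ell}\sum_{i\le j}\binom\ell i,
 \qquad
 \rho_j\coloneqq\min_{\varnothing\ne T\subseteq Y'}\frac{\rk_j(T)}{|T|}.
\]
We have $\Phi(j)\le\rho_j\le\Phi(j)/\delta'$. The upper bound comes from $T=Y'$. The lower bound is a known inequality (see \cite{NW15}): some Hamming ball of radius $j$ contains at least $\Phi(j)|T|$ points of $T$, and polynomials of degree $j$ interpolate every function on such a ball.

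We first locate the window. For integers $0\le u\le\ell/8$, the binomial tail satisfies
\[
 \tfrac1{15}\exp(-16u^2/\ell)\le\Phi(\ell/2-u)\le\exp(-2u^2/\ell);
\]
see \cite[Chapter~7]{MV08}. Let $p=\lfloor\ell/(100w^2)\rfloor$ and $J=\ell/2-pw$. Since $\delta'\le1$, the hypothesis gives $p\ge1$, and so $p\ge\ell/(200w^2)$. Also $2pw\le\ell/8$. Therefore
\[
 \rho_J\le\frac{\exp(-2p^2w^2/\ell)}{\delta'}\le\frac1{15},
 \qquad
 \rho_{J-pw}\ge\frac{\exp(-64p^2w^2/\ell)}{15}\ge\frac{e^{-0.64p}}{15}\ge\frac{2^{-p}}{15}.
\]
So in one of the $p$ consecutive windows of width $w$ between $J-pw$ and $J$, the value of $\rho$ at most doubles. Fix $j\le J-w$ with $\rho_{j+w}\le2\rho_j$. Note that $0<\rho_j\le1/15$.

Let $\Omega$ attain the minimum defining $\rho_{j+w}$, and set $\nu=\rho_j|\Omega|$. Let $W_i\subseteq\K^\Omega$ be the space of functions of degree at most $i$, so that $\dim W_{j+w}\le2\nu$. Define $h$, with values in $\{0,\dots,w\}$ on nonzero vectors, by
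\[
 \{h\ge a\}=W_{j+w-a}\qquad(a=1,\dots,w).
\]

For the first item, define $h'$ in the same way from the subspaces $fW_i+(1-f)W_i$. Then $h'\in\Split(f)$. Since $W_i\subseteq fW_i+(1-f)W_i\subseteq W_{i+d}$, we have $h\le h'\le h+d$. The subspace $\{h'\ge1\}$ has dimension at most $4\nu$. So in a common adapted basis, $h$ and $h'$ differ on at most $4\nu$ vectors, and by at most $d$ on each.

For the second item, let $h'\in\Split(Z)$. The fibers of $Z$ are single points, so $\{h'\ge w/2\}$ is the space $\K^T$ of functions supported on some set $T\subseteq\Omega$. Take a basis adapted to both $h$ and $h'$. If $|T|\ge|\Omega|/2$, then the number of basis vectors with $h=0$ and $h'\ge w/2$ is at least $|T|-2\nu\ge\nu/2$. If $|T|<|\Omega|/2$, then the number with $h=w$ and $h'<w/2$ is
\[
 \dim W_j-\dim(W_j\cap\K^T)=\rk_j(\Omega\setminus T)\ge\rho_j|\Omega\setminus T|\ge\nu/2.
\]
In both cases $\dist(h,h')^2\ge(\nu/2)(w/2)^2$.
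\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $\F$ is a finite field $\K$ with at least three elements. Indeed, the coefficients of $P$ generate a finitely generated ring, whose quotient by a maximal ideal is a finite field. Passing to this quotient, and then to an extension, preserves the Boolean values of $P$ on $Y$.

Take $B$ from Lemma~\ref{lem:key} with $\alpha=\eps/3$. Let $\delta=|Y|/2^m$, let $w=\lceil6k_0k^\alpha d\rceil$, and let $\ell$ be the largest even integer not exceeding $\kappa/(2\log(4k))$. We claim that
\begin{equation}\label{eq:density}
 \delta<30\exp\bigl(-\ell/(20000w^2)\bigr).
\end{equation}
Suppose not. Then $\ell>0$. Take $P'$ and $Y'$ from Lemma~\ref{lem:seed}, and then $\Omega$, $h$, and $\nu$ from Lemma~\ref{lem:window}. On $\Omega$ we have $P'=\Enc(Z)$ for an injective $Z\colon\Omega\to\zo^k$, and each bit of $\Enc(Z)$ has degree at most $d$. Lemma~\ref{lem:key} gives
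\[
 w\sqrt{\nu/8}\le\cost(Z)\le k_0k^\alpha\cdot2d\sqrt\nu .
\]
Since $2\sqrt8<6$, this contradicts the choice of $w$.

Now $\ell>\kappa/(2\log(4k))-2$, and $40000w^2\log(4k)\le d^2k^\eps$ once $k$ is large in terms of $\eps$. So \eqref{eq:density} gives $\delta\le32\exp(-\kappa/(d^2k^\eps))$.
\end{proof}

\subsection{Proof of the Splitting Lemma}\label{sec:split}

We use the following inequality. Its constant does not depend on $\overline\Gamma$, on the field, or on the dimension.

\begin{lemma}[Poincar\'e Inequality]\label{lem:poincare}
There is an absolute constant $C$ with the following property. Let $\overline\Gamma$ be a finite quotient of $\Gamma$, and let $x_\gamma\in\mathcal X$, for $\gamma\in\overline\Gamma$, satisfy $\dist(x_\gamma,x_{g\gamma})\le\lambda$ for all $\gamma$ and all $g\in S$. Then for every $\tau\in\Gamma$,
\[
 \E_{\gamma\in\overline\Gamma}\bigl[\dist(x_\gamma,x_{\tau\gamma})^2\bigr]\le C^2\lambda^2 .
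\]
\end{lemma}

We first analyze one level of the recursion.

\begin{lemma}[One Level]\label{lem:level}
Let $Z$ map $\Omega$ to strings of a fixed length over $\Sigma$. Suppose that $\cost(A_\gamma(Z))\le a$ and $\cost(D_{\gamma,g}(Z))\le b$ for all $\gamma$ and $g$. Then
\[
 \cost(Z)\le a+3C\sqrt{b(a+b)}.
\]
\end{lemma}

\begin{proof}
We omit the argument $Z$ from $A_\gamma$ and $D_{\gamma,g}$. Put $x_\gamma=\pi_{A_\gamma}h$.

Fix $\gamma$ and $g$, and let $F=(A_\gamma,D_{\gamma,g})$ and $y=\pi_Fh$. We have $y\in\Split(A_\gamma)$, and $\cost(F)\le\cost(A_\gamma)+b$ by Lemma~\ref{lem:proj}. So \eqref{eq:pyth} gives
\[
 \dist(x_\gamma,y)^2\le\cost(F)^2-\cost(A_\gamma)^2\le2ab+b^2 .
\]
By Lemma~\ref{lem:round}, $F$ has the same fibers as $(A_{g\gamma},D_{\gamma,g})$. Hence the same bound holds for $\dist(x_{g\gamma},y)^2$, and
\[
 \dist(x_\gamma,x_{g\gamma})\le\lambda\coloneqq3\sqrt{b(a+b)}.
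\]

Take $\tau$ from Lemma~\ref{lem:round}. By Lemma~\ref{lem:poincare}, some $\gamma$ has $\dist(x_\gamma,x_{\tau\gamma})\le C\lambda$. Let $x^*=\pi_{A_\gamma}x_{\tau\gamma}$. Lemmas~\ref{lem:proj} and~\ref{lem:round} show that
\[
 x^*\in\Split(A_\gamma,A_{\tau\gamma})=\Split(Z).
\]
The projection $\pi_{A_\gamma}$ is $1$-Lipschitz and fixes $x_\gamma$, so $\dist(x_\gamma,x^*)\le C\lambda$. Therefore $\cost(Z)\le\dist(h,x^*)\le a+C\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Recall that $\eta=c_0/\log B$, while $C$ does not depend on $B$. Choose $B$ so large that
\[
 0.92^\alpha+3C\sqrt{2\eta^\alpha}\le1 .
\]
Let $\mu$ be the largest cost of a bit of $\Enc(Z)$. We use induction on $k$. If $k\le k_0$, then $\Enc(Z)=Z$, and Lemma~\ref{lem:proj} gives $\cost(Z)\le k\mu\le k_0\mu$.

If $k>k_0$, put $\Lambda=k_0k^\alpha\mu$. The encodings of the roundings and carries are substrings of $\Enc(Z)$. By induction, Lemma~\ref{lem:level} applies with $a=0.92^\alpha\Lambda$ and $b=\eta^\alpha\Lambda$. Since $a+b\le2\Lambda$,
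\[
 \cost(Z)\le\bigl(0.92^\alpha+3C\sqrt{2\eta^\alpha}\bigr)\Lambda\le\Lambda.\qedhere
\]
\end{proof}

\subsection{Proof of the Poincar\'e Inequality}\label{sec:poincare}

Lemma~\ref{lem:poincare} is a quantitative form of the harmonic map approach to superrigidity. The method is due to Matsushima \cite{Mat62}, Corlette \cite{Cor92}, and Gromov and Schoen \cite{GS92}; see also \cite{MSY93,Pan98}. We give a proof because we need a constant that is independent of the building.

Let $\mathcal H=\mathrm{SL}_3(\R)/\mathrm{SO}_3$. Its tangent space at the base point is the space $\mathfrak p$ of traceless symmetric matrices. We use the inner product $\langle X,X'\rangle=\tr(X^{\mathsf T}X')$, and write $\Delta=\dv\nabla$ for the Laplacian. The first step is Matsushima's formula in pointwise form.

\begin{lemma}\label{lem:bochner}
Every smooth real function $\varphi$ on an open subset of $\mathcal H$ satisfies
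\[
 (\Delta\varphi)^2\ge\tfrac34|\nabla\varphi|^2+\dv\xi,
\]
where the vector field $\xi$ is a fixed $\mathrm{SL}_3(\R)$-invariant bilinear expression in $\nabla\varphi$ and $\nabla^2\varphi$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_5$ be an orthonormal basis of $\mathfrak p$. As $X$ ranges over an orthonormal basis of all symmetric matrices, $\sum_XXWX=\frac12(\tr(W)I+W^{\mathsf T})$ for every matrix $W$. Since $I$ is central, it follows that
\begin{equation}\label{eq:casimir}
 \sum_j[[W,X_j],X_j]=4W-\tr(W)I-W^{\mathsf T}=
 \begin{cases}3W&\text{if }W\in\mathfrak p,\\ 5W&\text{if }W^{\mathsf T}=-W.\end{cases}
\end{equation}

Lift $\varphi$ to $\mathrm{SL}_3(\R)$ and view traceless matrices as left-invariant vector fields. Covariant derivatives on $\mathcal H$ are then derivatives along the $X_i$. In particular, the gradient has entries $\varphi_i=X_i\varphi$, the Hessian $H$ has entries $\varphi_{ij}=X_iX_j\varphi$, and $\dv\xi=\sum_iX_i\xi_i$. Each $[X_i,X_j]$ is antisymmetric, so it annihilates $\varphi$. Hence $\varphi_{ij}=\varphi_{ji}$ and
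\[
 X_i\varphi_{jl}-X_j\varphi_{il}=[[X_i,X_j],X_l]\varphi .
\]

Let $\xi'_i=\varphi_i\Delta\varphi-\sum_j\varphi_j\varphi_{ij}$. By \eqref{eq:casimir},
\begin{equation}\label{eq:b1}
 \dv\xi'=(\Delta\varphi)^2-|H|^2+\sum_{i,j}\varphi_i\,[[X_i,X_j],X_j]\varphi
 =(\Delta\varphi)^2-|H|^2+3|\nabla\varphi|^2 .
\end{equation}
Next let $Q_{ijkl}=\langle[X_i,X_j],[X_k,X_l]\rangle$, and put
\[
 \xi''_i=\sum_{j,k,l}Q_{ijkl}\varphi_k\varphi_{jl},
 \qquad
 Q(H)=\sum_{i,j,k,l}Q_{ijkl}\varphi_{ik}\varphi_{jl}.
\]
For antisymmetric $W$ we have $\langle[X_i,X_j],W\rangle=\langle X_i,[W,X_j]\rangle$ and $[W,X_j]\in\mathfrak p$. So \eqref{eq:casimir} gives $\sum_{i,j}Q_{ijkl}[X_i,X_j]=5[X_k,X_l]$. As $Q_{ijkl}$ is antisymmetric in $i,j$,
\begin{equation}\label{eq:b2}
 \dv\xi''=Q(H)+\tfrac12\sum_{i,j,k,l}Q_{ijkl}\varphi_k\,[[X_i,X_j],X_l]\varphi
 =Q(H)+\tfrac{15}2|\nabla\varphi|^2 .
\end{equation}

To bound $Q(H)$ at a point, choose the $X_i$ to be eigenvectors of $H$, with eigenvalues $\lambda_i$. The tensor $T_{abce}=\sum_i\lambda_i(X_i)_{ab}(X_i)_{ce}$ has norm $|H|$. By Cauchy--Schwarz,
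\[
 Q(H)=\sum_{i,j}\lambda_i\lambda_j\bigl|[X_i,X_j]\bigr|^2
 =2\Bigl|\sum_i\lambda_iX_i^2\Bigr|^2-2\sum_{a,b,c,e}T_{abce}T_{bcea}\ge-2|H|^2 .
\]
So \eqref{eq:b2} gives $|H|^2\ge\frac{15}4|\nabla\varphi|^2-\frac12\dv\xi''$. Substituting into \eqref{eq:b1} proves the lemma with $\xi=\xi'-\xi''/2$.
\end{proof}

We use the following results of Gromov and Schoen \cite[Sections~1--2 and Theorem~6.4]{GS92}. See also \cite{KS93} for the energy $\mathcal E(U)=\int|\nabla U|^2$ of a map into a metric space and its basic properties. For the target $\R$ the statement is classical, with $\psi_i=1$.

\begin{theorem}[Gromov--Schoen]\label{thm:GS}
Let $\mathcal Y$ be $\R$ or a locally finite Euclidean building, and let $N'$ be a compact Riemannian manifold with smooth boundary. Among maps $N'\to\mathcal Y$ with the same boundary values as a given Lipschitz map, there is one of least energy, $U$. In the interior it has the following properties.
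\begin{enumerate}
\item $U$ is locally Lipschitz.
\item Call a point \emph{regular} if $U$ maps some neighborhood of it into a flat, that is, an isometric copy of a Euclidean space. The remaining points form a closed set of Hausdorff codimension at least two.
\item On every compact interior subdomain there are Lipschitz functions $0\le\psi_i\le1$ that vanish near the non-regular points, tend to $1$ at every regular point, and satisfy $\int|\nabla^2U|\,|\nabla\psi_i|\to0$.
\end{enumerate}
\end{theorem}

The constants implicit in this theorem depend on $\mathcal Y$. In the next proof they multiply only terms that tend to zero.

\begin{lemma}\label{lem:manifold}
Let $\Gamma'$ have finite index in $\Gamma$, let $N=\Gamma'\backslash\mathcal H$, and let $\mathcal Y$ be as in Theorem~\ref{thm:GS}. For every Lipschitz $f\colon N\to\mathcal Y$ there is $o\in\mathcal Y$ with
\[
 \int_N\dist(f,o)^2\le64^2\,\mathcal E(f).
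\]
\end{lemma}

\begin{proof}
The space $N$ is a compact connected manifold. We will find a Lipschitz map $f'$ with
\begin{equation}\label{eq:step}
 \mathcal E(f')\le\tfrac14\mathcal E(f)
 \qquad\text{and}\qquad
 \int_N\dist(f,f')^2\le32^2\,\mathcal E(f).
\end{equation}
Iterating \eqref{eq:step} gives a sequence that converges in $L^2$ to a map within distance $64\sqrt{\mathcal E(f)}$ of $f$. By lower semicontinuity the limit has energy zero, so it is constant. This proves the lemma.

Let $U\colon N\times[-16,16]\to\mathcal Y$ have least energy among maps equal to $f$ at both ends. Write $t$ for the second coordinate. Comparison with the map that is constant in $t$ gives $\mathcal E(U)\le32\mathcal E(f)$. By Cauchy--Schwarz in $t$, the slices of $U$ satisfy
\[
 \int_N\dist(f,U(\cdot,t))^2\le32\,\mathcal E(U)\le32^2\,\mathcal E(f).
\]
Interior slices are Lipschitz. It remains to find one of small energy.

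Near a regular point, write $U$ in orthonormal coordinates on a flat. Each coordinate $\varphi$ is a smooth harmonic function, so $\partial_t^2\varphi=-\Delta_N\varphi$. Here the subscript $N$ denotes differentiation along $N$. Hence
\[
 \tfrac12\partial_t^2|\nabla_N\varphi|^2
 =|\nabla_N\partial_t\varphi|^2+(\Delta_N\varphi)^2-\dv_N(\Delta_N\varphi\cdot\nabla_N\varphi).
\]
Apply Lemma~\ref{lem:bochner} and sum over the coordinates. With $e=|\nabla_NU|^2$ and $v=|\nabla_N\partial_tU|^2$, we get
\begin{equation}\label{eq:diffineq}
 \tfrac12\partial_t^2e\ge v+\tfrac34e+\dv_N\zeta,
 \qquad |\zeta|=O\bigl(|\nabla U|\,|\nabla^2U|\bigr).
\end{equation}
A different choice of flat or coordinates changes $U$ by a Euclidean isometry, which leaves $e$, $v$, and $\zeta$ unchanged. So \eqref{eq:diffineq} holds on the whole regular set.

Let $\chi(t)$ be smooth and compactly supported in $(-16,16)$, with $\chi=1$ on $[-8,8]$ and $|\chi'|\le1/4$. Multiply \eqref{eq:diffineq} by $\chi^2\psi_i$, which has compact support in the regular set, and integrate by parts once. Since $|\nabla U|$ is bounded on the support of $\chi$, all terms in which $\psi_i$ is differentiated tend to zero by Theorem~\ref{thm:GS}. Using $|\partial_te|\le2\sqrt{ev}$, we obtain
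\[
 \int\chi^2\psi_i\bigl(v+\tfrac34e\bigr)
 \le-\int\chi\chi'\psi_i\,\partial_te+o(1)
 \le\int\psi_i\bigl(\chi^2v+(\chi')^2e\bigr)+o(1).
\]
The two integrals involving $v$ are finite and cancel. The regular set has full measure, so letting $i\to\infty$ gives
\[
 \tfrac34\int_{N\times[-8,8]}e\le\tfrac1{16}\mathcal E(U)\le2\mathcal E(f).
\]
Thus the slices with $|t|\le8$ have average energy at most $\mathcal E(f)/6$. One of them satisfies \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poincare}]
Let $\Gamma'$ be the kernel of $\Gamma\to\overline\Gamma$, let $N=\Gamma'\backslash\mathcal H$, and regard $x_\gamma$ as defined for $\gamma\in\Gamma$. Since $\Gamma$ is cocompact, we can fix a smooth compactly supported $\omega\colon\mathcal H\to[0,1]$ with $\sum_{\gamma\in\Gamma}\omega(\gamma p)=1$ for all $p$. This choice does not depend on $\overline\Gamma$.

Let $f(p)\in\R\times\mathcal B$ be the barycenter of the points $x_\gamma$ with weights $\omega(\gamma p)$. The map $f$ is $\Gamma'$-invariant, so it is defined on $N$. Suppose that $p,p'$ are within distance one and that $\omega(\gamma p)$ and $\omega(\gamma'p')$ are nonzero. Then $\gamma'\gamma^{-1}$ lies in a fixed finite subset of $\Gamma$, and so $\dist(x_\gamma,x_{\gamma'})=O(\lambda)$. In a complete CAT(0) space, the barycenter is $1$-Lipschitz for the $1$-Wasserstein distance \cite[Theorem~6.3]{Stu03}. It follows that $f$ is $O(\lambda)$-Lipschitz, and that $\dist(f(p),x_\gamma)=O(\lambda)$ whenever $\omega(\gamma p)\ne0$. All these constants are absolute.

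Apply Lemma~\ref{lem:manifold} to the two components of $f$. We get a point $o\in\R\times\mathcal B$ with $\E_{p\in N}[\dist(f(p),o)^2]=O(\lambda^2)$. Hence
\[
 \E_{p\in N}\Bigl[\sum_{\gamma\in\Gamma}\omega(\gamma p)\dist(x_\gamma,o)^2\Bigr]=O(\lambda^2).
\]
On the left, every coset of $\Gamma'$ has the same total weight, namely $\int_{\mathcal H}\omega/\mathrm{vol}(N)$. So the left side equals $\E_{\gamma\in\overline\Gamma}[\dist(x_\gamma,o)^2]$. Since $\tau\gamma$ is also uniform in $\overline\Gamma$, the triangle inequality completes the proof.
\end{proof}

\section{Applications}\label{sec:apps}

Both applications use the Razborov--Smolensky simulation \cite{Raz87,Smo87}. Fix a power $q$ of a prime $p$ and a depth $\Delta$. An $\AC[q]$ circuit has unbounded fan-in AND, OR, and $\mathrm{MOD}_q$ gates, together with negations. Consider such a circuit of depth $\Delta$ with at most $s$ gates and at most $s$ outputs. Each output has a Boolean-valued probabilistic polynomial over $\F_p$ of degree $O(\log s)^\Delta$ and error $1/3$. Take the majority of $O(\log(s/\theta))$ independent copies for each output. This gives a random polynomial map of degree
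\begin{equation}\label{eq:RS}
 O(\log s)^\Delta\cdot\log(s/\theta)
\end{equation}
that, on each input, agrees with all outputs of the circuit with probability at least $1-\theta$.

\subsection{Sampling Lower Bounds for \texorpdfstring{$\AC[q]$}{AC0[q]}}\label{sec:circuits}

\begin{theorem}\label{thm:circuits}
Let $\Enc$ be the code of Theorem~\ref{thm:main} for $\eps=1/2$. Fix a prime power $q$ and a depth $\Delta$, and let $t=k^{1/(4\Delta+8)}$. For all large $k$, every $\AC[q]$ circuit $G\colon\zo^m\to\zo^n$ of depth $\Delta$ and size at most $2^t$ satisfies
\[
 \SD\bigl(G(U_m),\Enc(U_k)\bigr)\ge1-2^{-t}.
\]
\end{theorem}

Since $n=k^{O(1)}$, we have $t=n^{\Omega(1/\Delta)}$.

\begin{proof}
Use \eqref{eq:RS} with $s=2^t$ and $\theta=2^{-t-1}$. By averaging, some fixed map $P$ of degree $d=O(t^{\Delta+1})$ agrees with $G$ on all but a $\theta$ fraction of the seeds. We have $k^{1/2}/d^2=\Omega(t^2)$. So Theorem~\ref{thm:main} and the triangle inequality give distance at least $1-2^{5-\Omega(t^2)}-2^{-t-1}\ge1-2^{-t}$.
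\end{proof}

\subsection{Succinct Data Structures}\label{sec:ds}

Consider the problem of storing $z\in\zo^k$ so as to answer the $n=k^{O(1)}$ queries $\Enc(z)_1,\dots,\Enc(z)_n$. A \emph{representation with redundancy $r\ge0$} is an arbitrary map $R\colon\zo^k\to\zo^{k+r}$. The connection between sampling and such problems is due to Viola \cite{Vio12}.

\begin{theorem}\label{thm:ds}
Let $\Enc$ be the code of Theorem~\ref{thm:main}, let $k$ be large, and let $R$ have redundancy $r$.
\begin{enumerate}
\item If a degree-$d$ map $P$ satisfies $P(R(z))=\Enc(z)$ for a fraction $\delta>0$ of all $z$, then
\[
 r+\log(1/\delta)\ge k^{1-\eps}/d^2-5 .
\]
\item If an $\AC[q]$ circuit of depth $\Delta$ and size at most $s$, where $s\ge n$, maps $R(z)$ to $\Enc(z)$ for every $z$, then $r\ge k^{1-\eps}/O(\log s)^{2\Delta+2}-6$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first item, let $Y$ be the set of strings $R(z)$ for which $P(R(z))=\Enc(z)$. Then $P$ maps $Y$ injectively into the code, and $Y$ has density $\delta2^{-r}$. Apply Theorem~\ref{thm:general} with $\kappa=k$. For the second item, use \eqref{eq:RS} with $\theta=1/2$, fix a polynomial map that is correct for at least half of all $z$, and apply the first item.
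\end{proof}

The first item covers, for example, query algorithms that adaptively read $d$ parities of the memory. With $r=0$ it says that degree-$d$ maps compute $\Enc$ on at most a $2^{5-k^{1-\eps}/d^2}$ fraction of the inputs, even after an arbitrary relabeling of those inputs.

\section{Open Problems}\label{sec:open}

\paragraph{Extractors.}
Is there an explicit one-bit extractor for sources of high min-entropy sampled by $\AC[2]$ circuits? With exponentially small error, it would also give exponential correlation bounds of the kind proved in \cite{CHLLTV}. Our theorem concerns a function with many output bits, and it does not imply those bounds.

\paragraph{Simpler distributions.}
We do not know whether $\AC[2]$ can sample a uniform codeword of a good linear code over $\F_3$. A version of Lemma~\ref{lem:key} for such codes in characteristic two would show that it cannot.

\paragraph{Better dependence on the length.}
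Our degree bound is nearly $\sqrt k$ in terms of the entropy $k$, but only a small power of the length $n$. Is there an explicit distribution on $n$ bits that needs degree $n^{1/2-o(1)}$?

\end{document}
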